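# Fast population protocols compute exactly the predicates with a cut-off

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which predicates a finite-state population protocol can stably compute in sublinear expected parallel time. They are exactly the Boolean combinations of conditions $x(a)\ge k$, where $k$ is a constant. Each of these has a leaderless protocol that stabilizes in expected time $O(\log n)$. Every other predicate requires time $\Omega(n)$, even with an initial leader. This answers questions of Doty and Soloveichik and of Belleville, Doty and Soloveichik. The lower bound adapts the copycat and symbolic-graph method that Bouyer, Markey, Randour, Sangnier and Stan developed for register protocols.

## 1. Introduction

In a population protocol, $n$ finite-state agents interact in uniformly random pairs [2]. The protocol has *stabilized* once no continuation can change its output. Time is the number of interactions divided by $n$. Throughout, the number of states is independent of $n$.

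### Previous results

The stably computable predicates are the semilinear ones, with or without leaders [4, 11]. All of them can be computed without a leader in expected time $O(n)$ [3, 9]. The best previous results on sublinear stabilization time are the following.

* *Detection predicates*, the Boolean combinations of conditions $x(a)\ge1$, take time $O(\log n)$. Chen, Cummings, Doty and Soloveichik [7] showed that no other predicate can be computed if the protocol must be fast from *every reachable* configuration.
* Doty and Soloveichik [10] proved that leader election takes time $\Omega(n)$. Alistarh et al. [1] extended their method to leaderless majority.
* Belleville, Doty and Soloveichik [5] proved an $\Omega(n)$ bound for *leaderless* protocols computing any predicate that is not *eventually constant*. Eventually constant means constant on the inputs whose coordinates are all large.

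Two questions were left open.

1. **Does a leader help?** With a leader, every semilinear predicate has a protocol whose output *converges* in polylogarithmic time [3]. Doty and Soloveichik write that "the optimal stabilization time for stably computing semilinear predicates, even with an initial leader, is still an open question" [10]. The question is repeated in [5]. The account of lower bounds in the recent paper [12] still gives the bound for predicates only under leaderless initialization.
2. **What about eventually constant predicates?** For the simplest case, $\varphi(x_1,x_2)=[x_1\ge2]$, [5] notes that nothing faster than $O(n)$ is known.

### New results

A predicate $\varphi:\mathbb N^\Sigma\to\{0,1\}$ has a **cut-off** if, for some $K$, we have $\varphi(x)=\varphi(\min(x,K))$ for all $x$. The minimum is taken coordinatewise. Equivalently, $\varphi$ is a Boolean combination of conditions $x(a)\ge k$.

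**Theorem 1.**

**(a)** If $\varphi$ has a cut-off, then some leaderless protocol stably computes $\varphi$ in expected time $O(\log n)$ on all inputs. Its transitions are deterministic and depend only on the unordered pair of states.

**(b)** If $\varphi$ has no cut-off, then every protocol that stably computes $\varphi$, with any fixed multiset of leaders, needs expected time $\Omega(n)$ on some input of every sufficiently large size $n$.

In particular, majority, parity and equality need linear time even with a leader, whereas $[x_1\ge2]$ needs only logarithmic time. Part (b) is also new for leaderless protocols when $\varphi$ is eventually constant, as for $[x_1=1\wedge x_2\ge x_3]$.

Apart from predicates that are constant on all large populations, the optimal time of every semilinear predicate is therefore $\Theta(\log n)$ or $\Theta(n)$, and leaders do not change it (Corollary 9). The lower bound also extends to promise problems and to functions such as $\lfloor x/2\rfloor$ and $\min(x_1,x_2)$ (Theorems 4 and 5).

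### Method

Bouyer et al. [6] prove a cut-off theorem for networks communicating through a non-atomic register. They use a *copycat* property, which lets extra processes be inserted into a run. They also use a *symbolic graph*, which tracks boundedly many processes exactly and treats the others as abundant. They observe that their theorem fails for atomic operations, which can count modulo 2.

Population protocols are atomic, and have no copycat property in general. We show that speed restores one. In a fast run, two agents in rare states never meet. The exactly tracked part of the symbolic graph therefore evolves as a forest of separate lineages. A lineage that dies out can be duplicated or deleted, and this suffices to absorb extra input agents.

We also use bottlenecks and the last-descent argument of [7, 10], Rackoff's induction [16], and Euler-tour pumping in the style of Kosaraju [14]. Earlier expected-time bounds rely on initial configurations in which every present state is abundant. Ours does not.

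## 2. Model

A protocol has a finite state set $Q$, input states $\Sigma\subseteq Q$, a leader multiset $\ell\in\mathbb N^Q$, and an output bit for each state. It is leaderless if $\ell=0$. A *configuration* is a vector in $\mathbb N^Q$. On input $x\in\mathbb N^\Sigma$ the initial configuration is $\ell+x$, and $n=|\ell+x|$. We ignore the finitely many inputs with $n<2$.

A *transition* $t$ replaces a two-element multiset $\mathrm{pre}(t)$ by a two-element multiset $\mathrm{post}(t)$. Its *effect* is $\Delta t=\mathrm{post}(t)-\mathrm{pre}(t)$. We extend $\Delta$ additively to words and integer combinations of transitions, and write $\to^*$ for reachability. At each step, a uniformly random pair of agents performs a transition, possibly one of effect zero. For the lower bounds, any rule may be used to choose among several applicable transitions.

A configuration is *$b$-stable* if, in every configuration reachable from it, all agents output $b$. The protocol *stably computes* $\varphi$ if from $\ell+x$ it reaches a $\varphi(x)$-stable configuration with probability 1, and can never reach a stable configuration of the other output. Let $T(x)$ be the number of steps until a stable configuration is reached, divided by $n$.

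Extra agents can stay idle, so **the $b$-stable configurations are downward closed**.

A set is *semilinear* if it is a finite union of *linear* sets $z+\mathbb Np_1+\dots+\mathbb Np_s$. These are exactly the Presburger-definable sets. We use the theorem that every stably computable predicate, with or without leaders, is semilinear [4, 11].

A step is an *$H$-bottleneck* if both interacting agents are in states whose current count is less than $H$. Each step is an $H$-bottleneck with probability at most $(|Q|H)^2/(n(n-1))$. Suppose that every run from $\ell+x$ to a stable configuration contains an $H$-bottleneck. A union bound then gives

$$\Pr[T(x)\le t]\le \frac{(|Q|H)^2\,t}{n-1},\qquad\text{and hence}\qquad \mathbb E\,T(x)\ge\frac{n-1}{4(|Q|H)^2}.\tag{1}$$

For $J\subseteq Q$, we identify $\mathbb Z^J$ with the vectors supported on $J$. The unit vector of state $q$ is $e_q$. A word $t_1\cdots t_s$ is *$J$-enabled* at $c$ if
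$$\bigl(c+\Delta(t_1\cdots t_{i-1})\bigr)(q)\ge \mathrm{pre}(t_i)(q)\qquad\text{for all } i\le s \text{ and } q\in J.$$
This depends only on the restriction of $c$ to $J$. A word can be executed from $c$ exactly when it is $Q$-enabled at $c$.

## 3. A copycat lemma for fast runs

### 3.1 Making several counts large at once

**Lemma 2.** Let $G$ be a finite directed graph whose edges are labelled by transitions. Let $J\subseteq Q$ and $M\ge1$. There is a number $B=B(G,|J|,M)$ with the following property.

Suppose that a walk from node $p$ is $J$-enabled at $c\in\mathbb N^J$, and that each $q\in J$ has count at least $B$ at some moment of this walk. Then some walk from $p$ of length at most $B$ is $J$-enabled at $c$ and ends with all counts in $J$ at least $M$.

*Proof.* We use induction on $|J|$, taking $B=0$ for $J=\emptyset$. Let $B'$ be the bound for $|J|-1$, and let $V$ be the node set. Put $B_1=M+2B'$ and $B=|V|B_1^{|J|}+B'$.

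Consider the first moment at which some $q\in J$ has count at least $B_1$. Before this moment, the pair consisting of the node and the counts on $J$ takes at most $|V|B_1^{|J|}$ values. By removing repetitions, we reach the same node and counts within that many steps.

Since $B\ge B_1$, every coordinate in $J$ attains $B$ at or after this moment. Apply the induction hypothesis to the rest of the walk and to $J\setminus\{q\}$. The resulting walk has at most $B'$ steps, each using at most two agents in state $q$. So it is also $\{q\}$-enabled, and it leaves at least $M$ agents in $q$. ∎

### 3.2 Statement

To avoid passing repeatedly to subsequences, fix a non-principal ultrafilter on $\mathbb N$. "For almost all $k$" means "for a set of $k$ in the ultrafilter". We need two facts. Finitely many statements that each hold for almost all $k$ also hold simultaneously for almost all $k$. A sequence with finitely many values is constant for almost all $k$.

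A sequence of natural numbers is thus of one of two kinds. It is *bounded* if it equals some constant for almost all $k$. Otherwise it is *unbounded*, and it exceeds each given constant for almost all $k$.

A *family* $\rho$ consists of runs $\rho_k:c_k\to^*d_k$, given for almost all $k$. It is *fast* if, for each $H$, almost all $\rho_k$ have no $H$-bottleneck. Define

* $I$, the set of states $q$ for which $c_k(q)$ is unbounded;
* $F$, the set of states $q$ for which $d_k(q)$ is unbounded;
* $U$, the set of states whose maximum count along $\rho_k$ is unbounded.

Note that $I\cup F\subseteq U$.

A statement about $(j,k,N)$ holds *eventually* if, for almost all $j$, for almost all $k$, it holds for all sufficiently large $N$. The quantifiers are nested in this order. This notion is closed under finite conjunctions. Eventually, $c_k-c_j$ is positive on $I$ and zero elsewhere, and $d_k-d_j$ is positive on $F$ and zero elsewhere.

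**Lemma 3 (copycat lemma).** For every fast family there is a group homomorphism $A:\mathbb Z^I\to\mathbb Z^F$ such that, for each $v\in\mathbb Z^I$, eventually

$$c_j+N(c_k-c_j)+v\ \to^*\ d_j+N(d_k-d_j)+Av.\tag{2}$$

In words: after pumping the run, a change to the initially abundant states can be absorbed entirely by the finally abundant states.

### 3.3 Proof

**The symbolic graph.** Let $C=Q\setminus U$. The symbolic graph $\mathcal S$ has node set $\mathbb N^C$. It has an edge labelled $t$ from $r$ to $r+(\Delta t)|_C$ whenever $r\ge\mathrm{pre}(t)|_C$. Its walks from $r$ are exactly the words that are $C$-enabled at $r$.

The run $\rho_k$ projects to a walk in $\mathcal S$. For almost all $k$, these walks lie in one finite subgraph. So almost all of them have the same first node $p$, the same last node $p'$, and the same edge set $E$.

**Step 0: reduction to the strongly connected case.** We use lexicographic induction on $(|U|,|E|)$.

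If almost all runs are empty, or almost all consist of one fixed transition, then $I=F$ and the identity map satisfies (2). Also, if $\rho_k=\rho'_k\rho''_k$ and the lemma holds for $\rho'$ and $\rho''$, then it holds for $\rho$ by composing the two homomorphisms.

Suppose that some edge $e\in E$ is used a bounded number of times. Cut the runs immediately before and after each use of $e$. This gives a fixed finite number of fast families. Each of them is a single transition, or has a smaller set $U$, or has the same $U$ and uses only edges of $E\setminus\{e\}$. The induction hypothesis finishes this case.

We may therefore assume that $E\neq\emptyset$ and that every edge of $E$ is used an unbounded number of times. Let $G=(V,E)$ be the graph formed by these edges. It is connected, and an edge used twice by a walk lies on a cycle. Hence $G$ is strongly connected.

A *loop* is a closed walk at $p$ in $\mathcal S$, possibly empty. Let $\mathcal L$ be the set of effects of loops. Let $\mathcal L_G$ be the set of effects of loops that lie in $G$. Both are submonoids of $\mathbb Z^U$, so
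$$\Lambda=\{z:\ z\in\mathcal L-\mathcal L_G\ \text{ and }\ -z\in\mathcal L-\mathcal L_G\}$$
is a subgroup of $\mathbb Z^U$. Here $\mathcal L-\mathcal L_G$ is the set of differences.

**Step 1: $\Lambda+\mathbb Z^F=\mathbb Z^U$.** This is the step that uses speed. Let
$$W=\{q\in U: e_q\in\Lambda+\mathbb Z^F\},\qquad D=U\setminus W,$$
and suppose that $D\ne\emptyset$.

Since $F\subseteq W$, the number of agents of $d_k$ outside $W$ is bounded. Let $m$ exceed this number. Let $H$ exceed both $m+1$ and the bounds on the counts in $C$. For almost all $k$, the run $\rho_k$ obeys these bounds, projects into $G$, has no $H$-bottleneck, and at some moment has at least $m$ agents in $D$. Fix one such $k$.

Let $\sigma$ be the suffix of $\rho_k$ that starts at the last configuration with at least $m$ agents in $D$. This is not the final configuration, and one step moves only two agents. So $D$ holds at most $m+1$ agents throughout $\sigma$. Every state outside $W$ therefore has count less than $H$ throughout $\sigma$. As there is no $H$-bottleneck, *each step of $\sigma$ consumes at most one agent in a state outside $W$.*

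Regard the agents outside $W$ as tokens. Each step removes at most one token and creates at most two new ones. If a step removes a token, call the tokens it creates the children of that token. This arranges the tokens in a forest.

At the start of $\sigma$ there are at least $m$ tokens in $D$, and they are roots of disjoint trees. At the end there are fewer than $m$ tokens in total. So some tree, rooted at an initial token in a state $q\in D$, has no token left at the end.

Let $\tau$ be the subword of $\sigma$ formed by the steps that remove a token of this tree. Let $\sigma^-$ be the complementary subword. Every token created by $\tau$ is also removed by $\tau$, so
$$\Delta\tau\in-e_q+\mathbb Z^W.\tag{3}$$
In particular, $\Delta\tau$ vanishes on $C$.

*The tree can be copied.* Its root is not in $C$, so every token in $C$ that $\tau$ removes was created earlier by $\tau$. Thus $\tau$ is $C$-enabled at every node. It is therefore a loop, and $\Delta\tau\in\mathcal L\subseteq\mathcal L-\mathcal L_G$.

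*The tree can be deleted.* Every token that $\sigma^-$ removes was present initially or was created by $\sigma^-$. Thus $\sigma^-$ is a walk in $\mathcal S$ with the same endpoints as $\sigma$. Choose walks $\gamma,\gamma'$ in $G$ such that $\gamma\sigma\gamma'$ is a loop. Then
$$-\Delta\tau=\Delta(\gamma\sigma^-\gamma')-\Delta(\gamma\sigma\gamma')\in\mathcal L-\mathcal L_G .$$

Hence $\Delta\tau\in\Lambda$. By (3), $e_q\in\Lambda+\mathbb Z^W\subseteq\Lambda+\mathbb Z^F$. This contradicts $q\in D$, and Step 1 is proved.

For each $q\in I$, choose $Ae_q\in\mathbb Z^F$ with $Ae_q-e_q\in\Lambda$, and extend $A$ linearly. Now fix $v\in\mathbb Z^I$. There are a loop $\lambda'$ in $\mathcal S$ and a loop $\lambda$ in $G$ such that
$$Av-v=\Delta\lambda'-\Delta\lambda.\tag{4}$$
It remains to turn (4) into a run.

**Step 2: building and removing a buffer.** Let $\bar c$ be the common restriction of almost all $c_k$ to $U\setminus I$. Let $\bar d$ be the common restriction of almost all $d_k$ to $U\setminus F$. For every $M\ge1$, the graph $G$ contains:

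* a loop $\pi$ that is $(U\setminus I)$-enabled at $\bar c$, with $\bar c+\Delta\pi\ge M$ on $U\setminus I$;
* a walk $\pi'$ from $p$ to $p'$ that is $(U\setminus F)$-enabled at $\bar d-\Delta\pi'$, with $\bar d-\Delta\pi'\ge M$ on $U\setminus F$.

To obtain $\pi$, apply Lemma 2 with $J=U\setminus I$ and target $M+2|V|$. By the definition of $U$, almost all $\rho_k$ satisfy its hypothesis. Then return to $p$ along a path of length less than $|V|$.

To obtain $\pi'$, reverse all edges, transitions and runs. Apply the same argument from $p'$ and $\bar d$ with $J=U\setminus F$, again finishing at $p$. Then reverse the resulting walk.

**Step 3: assembling the run.** For a walk $\omega$ in $G$, let $\#\omega\in\mathbb N^E$ count its edges. For almost all $j$, for almost all $k$, the vector
$$h=\#\rho_k-\#\rho_j$$
is positive on every edge. Fix such $j$ and $k$, which we may assume have all the properties listed above.

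The vector $h$ is a circulation, meaning that inflow equals outflow at every node. By Euler's theorem, $G$ has a loop $\theta$ with $\#\theta=h$. Likewise, for each simple cycle $\gamma$ of $G$, it has a loop $\theta_\gamma$ with $\#\theta_\gamma=h+\#\gamma$.

Let $\Theta$ consist of $\theta$, all the $\theta_\gamma$, and $\lambda'$. Let $S$ be the total length of these loops. Take $\pi$ and $\pi'$ from Step 2 with $M=4S$. None of these choices depends on $N$.

Let $c$ and $d$ be the left and right sides of (2). Put $c'=c+\Delta\pi$ and $d'=d-\Delta\pi'$. As $N$ grows, $c$ tends to infinity on $I$, while it equals $\bar c$ on $U\setminus I$ and $p$ on $C$. Similarly, $d$ tends to infinity on $F$, while it equals $\bar d$ on $U\setminus F$ and $p'$ on $C$. So for large $N$,
$$c\to^*c',\qquad d'\to^*d,\qquad c'|_C=d'|_C=p,\qquad c',d'\ge4S\ \text{ on }U.$$
We must show that $c'\to^*d'$.

The vector $g=\#\rho_j-\#\lambda-\#\pi-\#\pi'$ is an integer circulation. Choose $N_1$ with $g+N_1h\ge0$, and decompose this circulation into simple cycles $\gamma_1,\dots,\gamma_s$. For $N\ge N_1+s$,
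$$g+Nh=\sum_{i=1}^s\#\theta_{\gamma_i}+(N-N_1-s)\,\#\theta .$$
By (4), we have $d'-c'=\Delta(g+Nh)+\Delta\lambda'$. Therefore
$$d'-c'=\sum_{\eta\in\Theta}n_\eta\,\Delta\eta\qquad\text{for some } n_\eta\in\mathbb N.$$

Let $\nu\ge1$ be an integer that bounds all the $n_\eta$. Execute the loops in $\nu$ stages, so that after stage $i$ each $\eta$ has been used $\lfloor i n_\eta/\nu\rfloor$ times. A stage uses each loop at most once, so it has at most $S$ steps.

After stage $i$, each count is within $2S$ of the corresponding coordinate of $c'+\frac i\nu(d'-c')$. Each count in $U$ is thus at least $2S$, so the next stage is $U$-enabled. It is also $C$-enabled, because it consists of loops. Hence $c'\to^*d'$, which proves (2). ∎

## 4. Lower bounds

We allow a promise: the protocol need only be correct on a set $X\subseteq\mathbb N^\Sigma$ of inputs.

**Theorem 4.** Let a protocol, possibly with leaders, stably compute $\varphi:X\to\{0,1\}$, where $\varphi^{-1}(0)$ and $\varphi^{-1}(1)$ are semilinear. For each $u\in\mathbb Z^\Sigma$ there is an $H$ with the following property. Suppose that

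* $x,x+u\in X$ and $\varphi(x)\ne\varphi(x+u)$, and
* $x(a)\ge H$ whenever $u(a)\ne0$.

Then every run from $\ell+x$ to a stable configuration contains an $H$-bottleneck. In particular, (1) holds for $x$.

*Proof.* Suppose not. For each $k$, take a counterexample for $H=k$. It consists of an input $x_k$ and a run $\rho_k:\ell+x_k\to^*d_k$ with $d_k$ stable and with no $k$-bottleneck. These runs form a fast family, and $u\in\mathbb Z^I$.

For some $b$, almost all $d_k$ are $b$-stable and almost all $x_k$ lie in the semilinear set
$$Y=\{x:\ x,x+u\in X,\ \varphi(x)=b\neq\varphi(x+u)\}.$$
So almost all $x_k$ lie in one linear subset of $Y$, say $x_k=z+\sum_i n_{k,i}\,p_i$. Each sequence $(n_{k,i})_k$ is bounded or unbounded. In both cases, eventually $n_{k,i}\ge n_{j,i}$. Hence eventually
$$y:=x_j+N(x_k-x_j)\in Y.$$

By Lemma 3, we can fix $j,k,N$ for which $y\in Y$ and
$$\ell+y+u\ \to^*\ d:=d_j+N(d_k-d_j)+Au,$$
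where $d$ agrees outside $F$ with almost all $d_i$. On $F$ the $d_i$ are unbounded, so $d\le d_i$ for almost all $i$. By downward closure, $d$ is $b$-stable. This contradicts $\varphi(y+u)\neq b$. ∎

For example, $u=2e_a$ gives the linear bound for majority even under the promise that there is no tie.

**Proof of Theorem 1(b).** The predicate $\varphi$ is semilinear. Since it has no cut-off, there is an $a\in\Sigma$ such that $x(a)$ takes arbitrarily large values on the semilinear set $\{x:\varphi(x)\ne\varphi(x+e_a)\}$. This set therefore contains a ray $z+\mathbb Np$ with $p(a)>0$.

For large $n$, write $n=|\ell+z+tp|+r$ with $0\le r<|p|$, and put $x=z+tp+re_a$. One of the two vectors $u=-re_a$ and $u=(1-r)e_a$ satisfies $\varphi(x+u)\neq\varphi(x)$. Only finitely many vectors $u$ arise in this way, and $x(a)\to\infty$ as $n\to\infty$. Theorem 4 gives $\mathbb E\,T(x)=\Omega(n)$. ∎

### Functions

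In function computation [5, 8], the output $\mathrm{out}(c)$ is the number of agents in designated states. A configuration is stable if no run from it changes this number. Stable configurations are again downward closed. Blank agents are treated as one more input coordinate, and the promise $X$ may require linearly many of them.

**Theorem 5.** Let a protocol, possibly with leaders, stably compute a function $f:X\to\mathbb N$ with semilinear graph. There is an $H$ with the following property. Let $a,a'\in\Sigma$, possibly equal. Suppose that $x(a),x(a')\ge H$ and
$$f(x+e_a+e_{a'})-f(x+e_a)-f(x+e_{a'})+f(x)\ne0,\tag{5}$$
with all four arguments in $X$. Then every run from $\ell+x$ to a stable configuration contains an $H$-bottleneck, so (1) holds for $x$.

*Proof.* It suffices to treat one pair $a,a'$. Repeat the proof of Theorem 4, with $Y$ the semilinear set defined by (5). Apply Lemma 3 simultaneously to the four vectors $v\in\{0,e_a,e_{a'},e_a+e_{a'}\}$.

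We obtain $y\in Y$ and a configuration $d$ such that, for all four $v$, the configuration $d+Av$ is stable and reachable from $\ell+y+v$. Thus $f(y+v)=\mathrm{out}(d)+\mathrm{out}(Av)$. This is affine in $v$, which contradicts (5) at $y$. ∎

Thus $\lfloor x_1/2\rfloor$, $\min(x_1,x_2)$, $\max(x_1,x_2)$ and $\max(x_1-x_2,0)$ all need linear time, even with a leader.

## 5. Counting to a constant in logarithmic time

Fix $a\in\Sigma$ and $k\ge1$. Call the agents with input $a$ *marked*, and let $m$ be their number.

**Proposition 6.** A leaderless protocol stably computes $[m\ge k]$ in expected time $O(\log n)$.

This implies Theorem 1(a). If $\varphi$ has cut-off $K$, run these protocols in parallel for all $a\in\Sigma$ and $k\le K$. Each agent computes an estimate of $\min(x,K)$ from their outputs and applies $\varphi$ to it. The stabilization time is at most the sum of the $K|\Sigma|$ stabilization times.

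For $k=1$ an epidemic suffices, so let $k\ge2$. The idea is that each marked agent may commit irrevocably to one label. Then $k$ distinct committed labels prove that $m\ge k$, and this proof can spread by epidemic without any two marked agents meeting.

If $m$ is large, random labels work. If $m$ is small, they fail too often. In that case the marked agents are few enough to drive a phase clock, and they try tentative labels in rounds until they see that $k$ distinct ones are present.

The components are standard: the level protocol of [4], coins read from other agents as in [1], a junta-driven clock as in [3, 13], and a slow backup as in [3]. We prove the properties we need.

### 5.1 The protocol

Each agent remembers whether it is marked. Its output is a *flag*, initially 0. A raised flag is never lowered, and it is passed on at every interaction. A *label* is a string in $\{0,1\}^k$. The following components run in parallel.

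**Levels.** Each marked agent has a level in $\{1,\dots,k\}$, initially 1. When two marked agents of the same level $i<k$ meet, one moves to level $i+1$. An agent at level $k$ raises its flag.

**Coins.** When two unmarked agents without coins meet, one receives a permanent coin 0 and the other a permanent coin 1. A marked agent *draws a bit* whenever it meets a coin holder, by reading that coin.

**Certificates.** Each marked agent has two write-once registers $\alpha$ and $\beta$, each able to hold a label. Every agent keeps the set of $\alpha$-labels and the set of $\beta$-labels that it knows of, including its own. Interacting agents merge the corresponding sets. An agent raises its flag if either set has at least $k$ elements.

**Writing $\alpha$.** After its first $k$ draws, a marked agent writes those $k$ bits to $\alpha$.

**Writing $\beta$.** We first describe an *ideal* version with unbounded clocks. Each agent has a clock $h\in\mathbb N$, initially 0. Its *round* is $\lfloor h/R\rfloor$, where $R=2000k+48$. Each agent also has a set $S$ of tentative labels, and each marked agent has a string $w$. Both are initially empty. An interaction performs the following operations in order.

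1. A marked agent with $|w|<k$ that draws a bit appends it to $w$. If now $|w|=k$, it adds $w$ to $S$.
2. If the two agents are in the same round, they merge their sets $S$.
3. A marked agent with $|w|=k$, $|S|\ge k$ and $\beta$ unwritten writes $w$ to $\beta$.
4. If the two clocks differ, both take the larger value. If they are equal, each marked participant increments its clock. An agent whose round has changed empties $S$ and $w$.

The *actual* protocol stores clocks modulo $4R$. It interprets the difference of two clocks as an integer strictly between $-2R$ and $2R$. If the difference is $2R$ modulo $4R$, it skips operations 2 and 4. It has finitely many states, and it agrees with the ideal protocol as long as all ideal clocks differ by less than $2R$.

Where a rule treats two agents differently, roles are assigned using a fixed order on their full actual states. If those states are equal, the choice does not affect the resulting multiset. The transitions are therefore deterministic and depend only on the unordered pair of states. The analysis holds for any assignment of roles.

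### 5.2 Correctness and a fallback bound

A level that is once occupied stays occupied, so an agent at level $k$ implies $m\ge k$. The existence of $k$ distinct $\alpha$-labels, or of $k$ distinct $\beta$-labels, also implies $m\ge k$. Hence, if $m<k$, no flag can ever be raised and the initial configuration is already stable.

Assume from now on that $m\ge k$. Let $T_1$ be the number of steps until there is an agent at level $k$, or $k$ distinct $\alpha$-labels, or $k$ distinct $\beta$-labels. After $T_1$, at most $k$ epidemics raise all flags. This takes $O(n\log n)$ expected steps, as computed in Lemma 7, and the configuration is then stable. So it suffices to show that $\mathbb E\,T_1=O(n\log n)$.

While level $k$ is empty, some level holds at least $\max(2,m/k)$ agents. Each step then raises a level with probability at least $m^2/(2k^2n^2)$. There are at most $km$ such increases. Therefore
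$$\text{from any reachable configuration, the expected number of steps until } T_1 \text{ is at most } 2k^3n^2/m.\tag{6}$$
This proves stable computation. It also proves the time bound when $m>n/2$.

Assume henceforth that $m\le n/2$ and that $n$ is large.

### 5.3 Epidemics and draws

Put $L=2k\lceil10\,n\ln n\rceil$. "With high probability" (w.h.p.) means with probability $1-O(n^{-3})$.

**Lemma 7.** Conditionally on the history up to any stopping time, the following hold w.h.p. within the next $L$ steps.

(i) An epidemic started at any agent reaches all agents.

(ii) Every marked agent draws at least $k$ bits.

*Proof.* (i) For one source, the duration $X$ is a sum of independent geometric variables with parameters $p_i=2i(n-i)/(n(n-1))\ge2/n$, for $1\le i<n$. Its mean is $\sum_i1/p_i\le n(1+\ln n)$. Moreover,
$$\mathbb E\,e^{X/n}\le\prod_i\Bigl(1-\frac1{np_i}\Bigr)^{-1}\le\exp\Bigl(\sum_i\frac{2}{np_i}\Bigr)\le e^2n^2 .$$
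Apply Markov's inequality and a union bound over the sources.

(ii) While there are fewer than $n/4$ coin holders, more than $n/4$ unmarked agents have no coin. Each step then creates two holders with probability at least $1/17$. By a Chernoff bound, w.h.p. there are at least $n/4$ holders after $L/2$ steps.

Split the remaining steps into $k$ equal blocks. A given marked agent draws no bit in a given block with probability at most $(1-\frac1{2n})^{10n\ln n}\le n^{-5}$. Take a union bound over agents and blocks. ∎

There are always equally many coins 0 and coins 1. So a drawn bit is fair, given the past and the identity of the drawing agent. We may therefore sample independent fair bits in advance and reveal a fresh one at each draw. The partner is then chosen uniformly among the holders of that value.

**The case $n^{1/8}<m\le n/2$.** Sample the $m$ labels $\alpha$ in advance. They are independent and uniform. The probability that some label is missing is at most $2^k(1-2^{-k})^m=O(n^{-3})$. By Lemma 7(ii), w.h.p. $T_1\le L$. By (6),
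$$\mathbb E\,T_1\le L+O(n^{-3})\cdot O(n^2)=O(n\log n).$$

### 5.4 The case $k\le m\le n^{1/8}$

Consider the ideal protocol. Let $s_i$ be the first step at which some clock equals $i$. Let $t_r=s_{rR}$ be the start of round $r$.

**Lemma 8.** For each $r$, w.h.p. $3L<t_{r+1}-t_r\le2RL$.

*Proof.* By Lemma 7(i), w.h.p. all clocks are at least $i$ at step $s_i+L$. If none exceeds $i$, the next interaction of a marked agent creates the value $i+1$. By Lemma 7(ii), w.h.p. $s_{i+1}-s_i\le2L$. This gives the upper bound.

For the lower bound, let $i\ge1$. Call the gap $s_{i+1}-s_i$ *short* if it is at most $s=\lfloor n\ln n/32\rfloor$.

At step $s_i$, only marked agents have clock $i$. Let $Z$ be the set reached by an epidemic started at step $s_i$ from all marked agents. Every agent with clock at least $i$ belongs to $Z$. Creating the value $i+1$ thus requires two members of $Z$ to meet.

Each step multiplies $\mathbb E|Z|$ by at most $1+2/n$. After $s$ steps, $\mathbb E|Z|\le n^{1/8}e^{2s/n}\le n^{3/16}$. So $|Z|$ exceeds $n^{1/4}$ by then with probability at most $n^{-1/16}$. While $|Z|\le n^{1/4}$, two of its members meet with probability at most $n^{-3/2}$ per step. Given the history up to $s_i$, the gap is therefore short with probability at most
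$$n^{-1/16}+s\,n^{-3/2}\le2n^{-1/16}.$$

Round $r$ contains at least $R-1$ gaps with $i\ge1$. The probability that 48 or more of them are short is at most $\binom R{48}(2n^{-1/16})^{48}=O(n^{-3})$. Otherwise at least $2000k$ gaps are not short. Their total length exceeds $62k\,n\ln n$, which is more than $3L$. ∎

Call round $r$ *good* if the bounds of Lemma 8 hold and the three consecutive blocks of $L$ steps after $t_r$ behave as follows.

* By the end of the first block, every agent is in round $r$.
* In the second block, every marked agent draws at least $k$ bits.
* In the third block, an epidemic from each agent reaches all agents.

Let $\mathcal G$ be the event that rounds $0,\dots,n-1$ are all good. By Lemmas 7 and 8, $\Pr[\mathcal G]=1-O(n^{-2})$. On $\mathcal G$, the rounds of any two agents differ by at most one until step $t_n$. Their clocks then differ by less than $2R$, so the actual and ideal protocols agree until $t_n$.

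Sample in advance independent uniform labels $\xi(v,r)$, one for each marked agent $v$ and round $r$. The label $\xi(v,r)$ supplies the bits that $v$ appends to $w$ in round $r$. This is legitimate because operation 1 precedes the clock update: the position of the next bit is determined before the partner is chosen.

Let $r^*$ be the first round in which the labels $\xi(v,r)$ take at least $k$ distinct values. Each round has this property independently, with probability at least $2^{-k^2}$. So $\mathbb E[r^*+1]\le2^{k^2}$ and $\Pr[r^*\ge n]=e^{-\Omega(n)}$.

Suppose that $\mathcal G$ holds and $r^*<n$. The set $S$ of an agent in round $r$ contains only labels $\xi(v,r)$ of that round. Hence no agent writes $\beta$ in a round before $r^*$. In round $r^*$, every marked agent completes its label by the end of the second block, and learns all the labels by the end of the third. So every marked agent $v$ writes $\beta=\xi(v,r^*)$. These labels take at least $k$ values, and therefore
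$$T_1\le t_{r^*+1}\le2RL\,(r^*+1)\le 2RLn .$$

The complementary event has probability $O(n^{-2})$. Split $T_1$ at the deterministic step $2RLn$, and apply (6) at that step. This gives
$$\mathbb E\,T_1\le2RL\cdot\mathbb E[r^*+1]+O(n^{-2})\cdot\bigl(2RLn+O(n^2)\bigr)=O(n\log n).$$
No independence between $\mathcal G$ and $r^*$ is needed. This proves Proposition 6 and Theorem 1(a). ∎

There is no conflict with [7]. Our protocol can reach configurations from which it is slow, but it does so too rarely to affect the expected time.

## 6. The complete classification

**Corollary 9.** Let $\varphi$ be a semilinear predicate that takes both values on arbitrarily large inputs. Its optimal worst-case expected stabilization time is $\Theta(\log n)$ if it has a cut-off, and $\Theta(n)$ otherwise. This holds both with and without leaders.

*Proof.* Given Theorem 1 and the leaderless $O(n)$ upper bound of [3, 9], only the $\Omega(\log n)$ bound remains.

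Let $K$ be a cut-off. The set of vectors $\min(x,K)$ with $|x|=s$ is the same for all $s\ge K|\Sigma|$. So $\varphi$ takes both values on the inputs of every large size. It follows that two inputs of that size differ in a single agent and have different values.

On one of these two inputs, at least $(n-1)/2$ agents start with the wrong output. Each of them must interact before stabilization. While $i$ of them have not yet interacted, a step involves one of these $i$ with probability at most $2i/n$, and it reduces $i$ by at most 2. Summing the expected waiting times gives $\Omega(n\log n)$ steps. ∎

The lower bounds concern stabilization with a fixed number of states. They do not apply to convergence, which can be much faster [3, 15], or to state sets that grow with $n$ [12]. The proof does not give an explicit value for the constant $H$.
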